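\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cO}{\mathcal{O}}

\begin{document}

\title[Non-real Resonances for the Helium Hamiltonian]{Autoionization of Circular States: Non-real Resonances for the Helium Atom Hamiltonian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study doubly excited states of the two-electron atom with a fixed nuclear charge $Z>1$. Below each excited threshold, and for each large total angular momentum, we locate a resonance built from two circular hydrogenic states and prove that its imaginary part is strictly negative. Thus helium has infinitely many non-real resonances accumulating at every excited threshold. We neither expand in $1/Z$ nor assume a Fermi golden rule condition. The proof has two main ingredients. A maximum principle shows that an embedded eigenfunction would stay close to a dilated coherent state throughout a complex sector. A contour integral shows that the Stark field of the outer electron makes this impossible.
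\end{abstract}

\maketitle
\tableofcontents

\section{Introduction: Autoionization of two-electron atoms}\label{sec:intro}

An atom with two electrons and a fixed nucleus of charge $Z>1$ is described by the Hamiltonian
\[
H=T+V,\qquad T=-\tfrac12\Delta_x-\tfrac12\Delta_y,\qquad V=-\frac{Z}{|x|}-\frac{Z}{|y|}+\frac1{|x-y|},
\]
on $L^2(\R^6)$. Helium is the case $Z=2$. The one-electron ion has the energies $e_k=-Z^2/(2k^2)$, and the essential spectrum of $H$ is $[e_1,\infty)$. If the repulsion is dropped, states with both electrons excited give eigenvalues embedded in this half-line. With the repulsion, such a state is expected to \emph{autoionize}: one electron falls to a lower level and the other escapes. This is the Auger effect, described by Fano \cite{fano} and observed in the absorption spectrum of helium by Madden and Codling \cite{MC}.

The mathematical setting is due to Aguilar, Balslev and Combes \cite{AC,BC} and Simon \cite{simon}. Resonances are the discrete eigenvalues of the dilated operator
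\[
H(\theta)=e^{-2i\theta}T+e^{-i\theta}V,\qquad 0<\theta<\pi/2 .
\]
They satisfy $\Im E\le0$. A non-real one describes a decaying state, while a real one is an eigenvalue of $H$. The general theory does not say which case occurs. Embedded eigenvalues do occur for helium, in symmetry sectors where the decay is forbidden by parity. The basic problem is to prove that the physical atom has any non-real resonance.

Simon \cite{simon} treated the repulsion as a perturbation, which after scaling is an expansion in $1/Z$, and identified the leading imaginary part with the Fermi golden rule; see also \cite[section XII.6]{RS}. This approach was developed further by Howland \cite{howland} and by Soffer and Weinstein \cite{SW}. It applies to a given level when $Z$ is large enough, and it gives no conclusion at $Z=2$. Agmon, Herbst and Skibsted \cite{AHS} showed that embedded eigenvalues of many-body operators are unstable under suitable changes of the potentials, but this does not decide the question for the Coulomb potential itself. Lower bounds on very small widths are known for semiclassical $2\times2$ systems, by work of Grigis and Martinez \cite{GM} and Martinez and Sordoni \cite{MS}. In the physics literature, autoionization rates at large angular momentum are computed perturbatively and are found to be extremely small \cite{poirier,MG}. We know of no earlier proof that helium has a non-real resonance.

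In this paper, we solve this problem for every $Z>1$. Let $\cH_L$ be the subspace of $L^2(\R^6)$ on which the total angular momentum and its third component both equal $L$. Let $\cH_L^\pm$ be the singlet and triplet subspaces, on which the exchange $(\cS\psi)(x,y)=\psi(y,x)$ equals $\pm1$. For an integer $N\geq2$, we put
\[
z=Z-1,\quad n=L-N+2,\quad E_L^0=e_N-\frac{z^2}{2n^2},\quad \cD_L=\Big\{E:\ |E-E_L^0|\le\frac{z^2}{4n^3}\Big\}.
\]
The energy $E^0_L$ belongs to two electrons in circular states, with principal quantum numbers $N$ and $n$, turning in the same direction. Our main result is the following.

\begin{theorem}\label{thm:main}
Fix $Z>1$, $N\ge2$, and $0<\theta<\pi/2$. There are constants $L_0$ and $C_0$ such that, for every $L\ge L_0$ and either sign, the spectrum of $H(\theta)$ on $\cH_L^\pm$ in the disk $\cD_L$ consists of one algebraically simple eigenvalue $E_L^\pm$. It satisfies
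\[
|E_L^\pm-E_L^0|\le C_0L^{-4}\qquad\mbox{and}\qquad \Im E_L^\pm<0 .
\]
In particular, every excited threshold $e_N$ is a limit of non-real singlet resonances and of non-real triplet resonances.
\end{theorem}

By rotation invariance, each $E_L^\pm$ accounts for a cluster of $2L+1$ coinciding resonances. The proof is by contradiction, so it gives neither a value for $L_0$ nor a lower bound on the width.

Our starting point is the work of Hislop and Villegas-Blas \cite{HV} on the hydrogen atom in a weak external field. They isolate the resonances near a high hydrogenic level by comparing Riesz projections of dilated operators, and they control the unbounded Stark potential with analytically continued coherent states. Here the field is produced by the second electron. If that electron occupies the coherent state of a circular Kepler orbit, at a distance of order $L^2$, it acts on the ion through the Stark potential $x\cdot y/|y|^3$. This has size $L^{-4}$ while the level spacing is $L^{-3}$, so $1/L$ replaces $1/Z$ as the small parameter.

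The width is expected to be smaller than any power of $1/L$, and detecting it takes two new steps. First, we show that if $E_L^\pm$ were real, the eigenfunction would be approximated by the dilated circular state throughout a complex sector, with an error of order $1/L$ in a suitable weighted norm. This includes distances of order $L^{1/2}$, far inside the centrifugal barrier. Second, we show that at those distances the error solves an explicit limit equation that has no solution of the permitted growth. Looking for an effect beyond all orders in a rescaled complex region is a known strategy, see Kruskal and Segur \cite{KS}. Our use of weights for holomorphic functions is in the spirit of Sj\"ostrand \cite{sjostrand}.

\subsection{Contents}

Section \ref{sec:scaling} introduces coordinates adapted to dilations. In section \ref{sec:res}, we construct $E_L^\pm$ and prove resolvent estimates at a fixed complex radius. The weighted estimate for a hypothetical embedded eigenfunction is proved in section \ref{sec:weighted}. In section \ref{sec:stark}, we derive the limit equation and finish the proof of Theorem \ref{thm:main}. The appendix contains an estimate for radial equations. Throughout, $Z$ and $N$ are fixed, $L$ is large, and $c,C$ are positive constants independent of $L$.

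\section{Scaling}\label{sec:scaling}

Write $x=r_1\hat x$ and $y=r_2\hat y$. For $|l-\ell|\le L\le l+\ell$, let $\cY_{l\ell}(\hat x,\hat y)$ be the normalized highest weight vector of angular momentum $L$ formed from spherical harmonics of degree $l$ in $\hat x$ and $\ell$ in $\hat y$. Let $\cK$ be the closed span of these vectors. When $l+\ell=L$, we take
\begin{equation}\label{eq:Y}
\cY_{l\ell}=Y_l(\hat x)Y_\ell(\hat y),\qquad Y_l(\hat x)=c_l(\hat x_1+i\hat x_2)^l,\quad c_l>0 .
\end{equation}
We identify $\psi\in\cH_L$ with $\Psi=r_1r_2\psi\in L^2(\R_+^2;\cK)$ and denote its components by $\Psi_{l\ell}$. For $k>l$, let $\varphi_{kl}$ be the real normalized eigenfunction with eigenvalue $e_k$ of
\[
\mathfrak h_l=-\frac12\partial_r^2+\frac{l(l+1)}{2r^2}-\frac Zr .
\]
The interaction that remains after the ion has screened the outer electron is
\[
W=|x-y|^{-1}-|y|^{-1}.
\]

As in Macek's description of doubly excited states \cite{macek}, we set $r_1=\rho\sin\alpha$ and $r_2=\rho\cos\alpha$, so that dilations act on $\rho$ alone. We regard $\Psi(\rho)$ as an element of $\cF=L^2((0,\pi/2);\cK)$, with exchange subspaces $\cF^\pm$. Put $\nu=L+2$ and $D=\rho\partial_\rho$. If $\Psi=\rho^\nu g$, then
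\begin{equation}\label{eq:hyper}
(H-E)\Psi=\rho^\nu\Big(A(\rho)-E-\frac{D^2+2\nu D}{2\rho^2}\Big)g ,
\end{equation}
where
\begin{gather*}
A(\rho)=\frac{\Lambda-\nu^2}{2\rho^2}+\frac1\rho\Big(\frac1{|\hat x\sin\alpha-\hat y\cos\alpha|}-\frac Z{\sin\alpha}-\frac Z{\cos\alpha}\Big),\\
\Lambda=-\partial_\alpha^2+\frac{l(l+1)}{\sin^2\alpha}+\frac{\ell(\ell+1)}{\cos^2\alpha}.
\end{gather*}
The operator $\Lambda$ represents $4-\Delta_{\Sp^5}$, and its form domain has Dirichlet conditions in $\alpha$. A harmonic polynomial of angular momentum $L$ has degree at least $L$, so $\Lambda\geq\nu^2$. For complex $\rho$ we always write
\[
\rho=Re^{i\vartheta},\qquad s=\log R,\qquad \Omega=\nu/R^2,\qquad \theta_0=3\pi/8 .
\]
For $f\in\cF$, the unitarily rescaled function $f^R(\xi)=R^{-1/2}f(\xi/R)$ is extended by zero to $\xi\in(0,\infty)$.

\section{Resonances of the helium Hamiltonian}\label{sec:res}

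\subsection{Dilation analyticity}

We use the following standard results. They hold on each $\cH_L^\pm$, since rotations and $\cS$ commute with dilations.

\begin{theorem}[{\cite{BC}, \cite[section XIII.10]{RS}}]\label{thm:BC}
Let $0<\theta<\pi/2$.
\begin{enumerate}
\item The essential spectrum of $H(\theta)$ is contained in the union of the half-lines $e+e^{-2i\theta}[0,\infty)$, where $e\in\{0,e_1,e_2,\dots\}$.
\item The spectrum off these half-lines is discrete and lies in $\Im E\le0$. An eigenvalue and its algebraic multiplicity do not change with $\theta$ until it meets one of the half-lines.
\item A real number $E\notin\{0,e_1,e_2,\dots\}$ is an eigenvalue of $H(\theta)$ if and only if it is an eigenvalue of $H$. For a corresponding eigenfunction $\psi$ of $H$, the map $s\mapsto e^{3s}\psi(e^s\cdot)$ extends to a holomorphic $H^2(\R^6)$-valued function on $|\Im s|<\pi/2$.
\end{enumerate}
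\end{theorem}

\subsection{Resonances}

We first locate $E_L^\pm$. The projections in the proof are dilated versions of those of Feshbach \cite{feshbach} and of Hahn, O'Malley and Spruch \cite{HOS}.

\begin{proposition}\label{prop:exist}
For large $L$, the spectrum of $H(\theta)$ on $\cH_L^\pm$ in $\cD_L$ is one algebraically simple eigenvalue $E_L^\pm$, and $|E_L^\pm-E_L^0|\le C_0L^{-4}$.
\end{proposition}

\begin{proof}
1. Let $\epsilon_0>0$ be a small constant. For large $L$, the half-lines of Theorem \ref{thm:BC} miss $\cD_L$ at all angles between $\epsilon_0/L$ and the given one. We may therefore take $\theta=\epsilon_0/L$.

Let $h_x$ and $h_y$ be the dilated one-electron Hamiltonians with charge $Z$, and let $P^x$ and $P^y$ be their Riesz projections for $e_1,\dots,e_N$. These are built from finitely many exponentially decaying eigenfunctions. They are bounded on $H^1$ and $H^2$ and depend smoothly on $\theta$. The eigenfunctions have angular momenta less than $N$, so $P^xP^y=0$ on $\cH_L$. Put $Q=1-P^x-P^y$ and
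\[
\tilde H=(h_x+h_y+e^{-i\theta}|y|^{-1})P^x+(h_x+h_y+e^{-i\theta}|x|^{-1})P^y+QH(\theta)Q .
\]
This operator commutes with $P^x$, $P^y$ and $\cS$. The difference $\cW=H(\theta)-\tilde H$ is infinitesimally $T$-bounded, and
\[
\cW P^x=e^{-i\theta}WP^x,\qquad \cW Q=e^{-i\theta}(P^x+P^y)|x-y|^{-1}Q .
\]
Each of the eigenfunctions $\phi$ above satisfies
\[
\int|\phi(x)|^2W^2\,dx\le C|y|^{-4},\qquad \int|\phi(x)|^2\,\frac{|x|^2+|y|^2}{|x-y|^{2}}\,dx\le C .
\]
On the range of $P^x$ we have $\ell\geq n-1$, so Rellich's inequality gives $\||y|^{-2}f\|\le CL^{-2}\|\Delta_yf\|$ there. On $\cH_L$, Hardy's inequality gives $\|\rho^{-1}f\|\le CL^{-1}\|\nabla f\|$. Hence
\begin{equation}\label{eq:Wbound}
\|\cW P^xf\|\le CL^{-2}\|\Delta_yP^xf\|,\qquad \|\cW Qf\|\le CL^{-1}\|Qf\|_{H^1}.
\end{equation}

\noindent
2. In each channel $(l,\ell)$, one electron has angular momentum at least $L/2$. Since the repulsion is positive, at $\theta=0$ we have $QHQ\geq(e_{N+1}-2Z^2L^{-2})Q$. Changing the angle from $0$ to $\theta$ changes $Q$ and the form of $H$ by $\cO(\theta)$ in the $H^1$ norm. Therefore
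\[
\Re\langle f,(\tilde H-E)f\rangle\ge c\|f\|_{H^1}^2,\qquad f=Qf,\quad \Re E\le e_N .
\]
The resolvent set of $\tilde H$ contains all large negative numbers. It follows that on the range of $Q$ the resolvent exists for $E\in\cD_L$ and is uniformly bounded from $L^2$ to $H^1$.

\noindent
3. The range of $P^x$ is a sum of a bounded number of channels, labeled by $k\le N$ and $(l,\ell)$. In each of them $\tilde H-E$ acts as $h^z_\theta-\varepsilon$, where $\varepsilon=E-e_k$ and
\[
h^z_\theta=e^{-2i\theta}T_\ell-e^{-i\theta}z/r,\qquad T_\ell=-\tfrac12\partial_r^2+\ell(\ell+1)/(2r^2).
\]
Hardy's inequality gives $\|f/r\|\le CL^{-1}\|T_\ell^{1/2}f\|$, and so
\begin{equation}\label{eq:Tell}
\|T_\ell f\|\le2\|h^z_\theta f\|+CL^{-2}\|f\| .
\end{equation}
If $k<N$, then $\Re\varepsilon\geq c$ and $|\Im\varepsilon|\le CL^{-3}$. Thus
\[
-\Im\, e^{i\theta}\langle f,(h^z_\theta-\varepsilon)f\rangle=\sin\theta\,\langle f,T_\ell f\rangle+\Im(e^{i\theta}\varepsilon)\|f\|^2\ge c\theta\|f\|^2,
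\]
and \eqref{eq:Tell} yields $\|T_\ell(h^z_\theta-\varepsilon)^{-1}\|\le CL$.

Now let $k=N$. The eigenvalues of $h^z_0$ are $-z^2/(2j^2)$ with $j>\ell$. The only one with $e_N-z^2/(2j^2)\in\cD_L$ has $j=n$, and it occurs only for $(l,\ell)=(N-1,n-1)$. For $E\in\partial\cD_L$, the resolvent of $h_0^z$ is $\cO(L^3)$, so $\|T_\ell(h^z_0-\varepsilon)^{-1}\|\le CL$ by \eqref{eq:Tell}. Also $\|(h_\theta^z-h_0^z)(h_0^z-\varepsilon)^{-1}\|\le C\theta L$. For small $\epsilon_0$, the bound $CL$ and the rank of the Riesz projection therefore persist up to the angle $\theta$. The eigenvalue does not move, because its eigenfunction is dilation analytic. The maximum principle in $E$ now gives
\[
|E-E_L^0|\,\|T_\ell(h^z_\theta-\varepsilon)^{-1}\|\le CL^{-2},\qquad E\in\cD_L\setminus\{E_L^0\}.
\]

\noindent
4. The range of $P^y$ is treated by symmetry. So $E_L^0$ is the only spectral point of $\tilde H$ in $\cD_L$, and it is simple on each $\cH_L^\pm$. By \eqref{eq:Wbound},
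\[
\|\cW(\tilde H-E)^{-1}\|\le CL^{-1}+CL^{-4}|E-E_L^0|^{-1}.
\]
This is at most $1/2$ for $E\in\cD_L$ with $|E-E_L^0|\geq C_0L^{-4}$, if $C_0$ is large. The Riesz projections of $\tilde H+t\cW$ for $\cD_L$ are thus continuous in $t\in[0,1]$ and have rank one.
\end{proof}

\subsection{Resolvent estimates}

When $\Omega$ is small, $A(\rho)$ behaves like the dilated Hamiltonian of the ion. The next lemma makes this precise. Let
\[
\Sigma=\{\lambda\neq0:\ \pi/6\le\arg\lambda\le13\pi/12\}.
\]

\begin{lemma}\label{lem:fiber}
Let $0\le\vartheta\le\theta_0$, and let $f\in\cF^\pm$ be a unit vector in the domain of $\Lambda$.
\begin{enumerate}
\item If $\lambda\in\Sigma$ and $|\lambda|\geq C(1+\Omega)$, then $\|(A(\rho)-\lambda)f\|\geq c|\lambda|$.
\item Suppose that along a sequence $L\to\infty$, $\Omega\to0$, $\lambda\to\lambda_\infty\in\Sigma$, and $(A(\rho)-\lambda)f\to0$. Then $\lambda_\infty=e_k$ for some $k$.
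\item There is $c_1>0$ such that, if $L^{-1}$, $\Omega$ and $\vartheta$ are at most $c_1$, then
\[
\|(A(\rho)-e_N)f\|+\max_{l<N,\ \ell}|\langle\varphi_{Nl},f^R_{l\ell}\rangle|\geq c_1 .
\]
\end{enumerate}
The same holds with $(\vartheta,\lambda)$ replaced by $(-\vartheta,\bar\lambda)$.
\end{lemma}

\begin{proof}
1. Write $A=e^{-2i\vartheta}B+e^{-i\vartheta}(U'-U)$. Here $B=(\Lambda-\nu^2)/(2R^2)$, the repulsion $U'$, and the nuclear attraction $U$ are all nonnegative. In the variable $\xi=R\alpha$,
\[
B+2\Omega\geq-\tfrac12\partial_\xi^2+Y,\qquad Y=\frac1{2R^2}\Big(\frac{l^2}{\sin^2\alpha}+\frac{\ell^2}{\cos^2\alpha}-L^2\Big).
\]
The sum of the two fractions in parentheses is at least $(l+\ell)^2$, and $\ell^2-L^2\geq-2lL$. Hence
\begin{equation}\label{eq:Ybound}
Y\geq\max\{0,\ l^2/(2\xi^2)-l\Omega\}.
\end{equation}
Let $d$ be the distance from $\xi$ to the ends of $(0,\pi R/2)$. Since $U\le C/d$, Hardy's inequality gives $U\le\epsilon(B+2\Omega)+C_\epsilon$ for every $\epsilon>0$.

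The numbers $e^{-2i\vartheta}$, $e^{-i\vartheta}$ and $-\lambda$ have arguments in $[-5\pi/6,\pi/12]$. We multiply $\langle f,(A-\lambda)f\rangle$ by $e^{3\pi i/8}$, take the real part, and drop the term with $U'$. This gives
\begin{equation}\label{eq:numrange}
c\,(\langle f,Bf\rangle+|\lambda|)\le\|(A-\lambda)f\|+\langle f,Uf\rangle ,
\end{equation}
and part (1) follows.

\noindent
2. In the situation of part (2), $R\to\infty$, and we may assume that $\vartheta\to\vartheta_\infty$. By \eqref{eq:numrange}, $\|\partial_\xi f^R\|$ and $\langle f,Yf\rangle$ are bounded, and $\langle f,Uf\rangle\geq c$. For any $X>0$,
\[
\langle f,Uf\rangle\le C/X+C\|\partial_\xi f^R\|\,\|f^R\|_{L^2(d\le X)} .
\]
Fix $X$ large. By exchange symmetry, the norm of $f^R$ on $(0,X)$ is bounded below. By \eqref{eq:Ybound}, the channels with large $l$ contribute little to this norm. Since $|\ell-L|\le l$, a bounded number of channels remain. By compactness, along a subsequence some component $f^R_{l\ell}$, with $l$ and $\ell-L$ fixed, converges weakly to a nonzero $f_\infty\in H_0^1(0,\infty)$.

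For bounded $\xi$, the terms $U'$, $Z/(R\cos\alpha)$ and $(\ell(\ell+1)\cos^{-2}\alpha-\nu^2)/R^2$ tend to zero. Therefore
\[
\Big[e^{-2i\vartheta_\infty}\Big(-\frac12\partial_\xi^2+\frac{l(l+1)}{2\xi^2}\Big)-e^{-i\vartheta_\infty}\frac Z\xi\Big]f_\infty=\lambda_\infty f_\infty .
\]
This is the dilated radial hydrogen equation, and $\lambda_\infty\notin e^{-2i\vartheta_\infty}[0,\infty)$. Its regular solution, a Whittaker function, is square integrable only if $\lambda_\infty=e_k$ with $k>l$. In that case $f_\infty$ is a multiple of $\varphi_{kl}(e^{i\vartheta_\infty}\xi)$. This proves part (2).

\noindent
3. If part (3) were false, we would obtain a sequence as in part (2) with $\vartheta_\infty=0$ and $\lambda_\infty=e_N$. Its limit $f_\infty$ would be a nonzero multiple of $\varphi_{Nl}$ orthogonal to $\varphi_{Nl}$, which is absurd. The last assertion is proved in the same way.
\end{proof}

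\section{A weighted estimate for embedded eigenfunctions}\label{sec:weighted}

In this section $\Psi\in\cH_L^\pm$ is an eigenfunction of $H$ itself, with a real eigenvalue $E$ such that $|E-E_L^0|\le C_0L^{-4}$. We put
\[
\kappa=\sqrt{2(e_N-E)},\qquad \mu=z/\kappa=n+\cO(L^{-1}).
\]
We compare $\Psi$ with $\Psi_0\pm\cS\Psi_0$, where
\[
\Psi_0=r_1^Ne^{-Zr_1/N}\,r_2^\mu e^{-\kappa r_2}\,\cY_{N-1,n-1}.
\]
For $\mu=n$, the factor depending on $y$ is the hydrogen coherent state of a circular orbit. A direct calculation gives
\begin{equation}\label{eq:F0}
F_0\equiv(H-E)\Psi_0=\Big(W+\frac{n(n-1)-\mu(\mu-1)}{2r_2^2}\Big)\Psi_0 ,
\end{equation}
and the numerator is $\cO(1)$.

The weight depends on a small parameter $\delta$ and a large parameter $\tau$, with $1\le\tau\le\log L$. Constants are independent of $\tau$. They may depend on $\delta$, except in expressions of the form $C\delta$ or $C\delta^2$. Put $R_0=e^{s_0}=(\tau\nu)^{1/2}$ and
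\[
\varpi(r)=(r/R_0)^{1/2}r^\mu(e^{-\kappa r}+e^{-5\mu}),\qquad \chi=\frac{R^2}{R+\nu}.
\]
We note that
\begin{equation}\label{eq:chi}
\chi\le\partial_s\chi\le2\chi,\quad |\partial_s^2\chi|\le4\chi,\quad \frac34\le\frac{\chi(\chi+\nu)}{R^2}\le1,\quad \kappa R\le C\Big(1+\frac\chi L\Big).
\end{equation}
Fix a smooth convex function $K$ with $K=0$ on $[0,\infty)$ and $K'=-1$ on $(-\infty,-1]$. For $0\le\vartheta<\theta_0$, let
\[
m(\vartheta)=\delta(\vartheta+m_1(\vartheta)),\qquad m_1(\vartheta)=\frac{(\vartheta-\pi/3)_+^3}{\theta_0-\vartheta}.
\]
On the sector $|\vartheta|<\theta_0$ we define
\[
\Phi(s,\vartheta)=(\chi+\tau)\,m(|\vartheta|)+\tau K(s-s_0+|\vartheta|/10).
\]

Let $\eta$ be a smooth nonincreasing function, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put $b(r)=(r^2/L)^{1/4}$. For a constant $a$, we set
\[
\Xi=\Psi-a(\Psi_0\pm\cS\Psi_0),\qquad F=(H-E)\Xi=-a(F_0\pm\cS F_0),
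\]
and, for $l<N$,
\begin{equation}\label{eq:w}
w_{l\ell}(r)=\int_0^\infty\tilde\varphi_l(r_1,r)\,\Xi_{l\ell}(r_1,r)\,dr_1,\qquad \tilde\varphi_l(r_1,r)=\varphi_{Nl}(r_1)\,\eta(r_1/b(r)).
\end{equation}
We choose $a$ so that
\begin{equation}\label{eq:norm}
w_{N-1,n-1}(R_0)=0 .
\end{equation}
This is possible because $\Psi_0$ makes a nonzero contribution to this integral and $\cS\Psi_0$ makes none. The main result of this section is the following estimate.

\begin{theorem}\label{thm:weighted}
For each sufficiently small $\delta>0$ there are $\tau$, $L_1$ and $C$ such that every eigenfunction as above with $L\geq L_1$ satisfies
\[
M\equiv\sup_{R>0,\ |\vartheta|<\theta_0}\ \frac{R^{1/2}\|\Xi(\rho)\|}{\varpi(R)\,e^{\Phi}}\ \le\ \frac{C|a|}{L}.
\]
\end{theorem}

We argue by contradiction. If the theorem fails for a given $\delta$, there is a sequence of eigenfunctions along which
\begin{equation}\label{eq:contra}
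\tau\to\infty,\qquad L\geq e^\tau,\qquad M>0,\qquad |a|=o(LM).
\end{equation}
All limits below refer to this sequence, and we pass to subsequences freely. We first check that the supremum is attained. We then show that it is attained near the real axis, where it is detected by one of the functions $w_{l\ell}$. Finally, the radial equations show that all of these functions are too small for that.

\subsection{Step 1. Estimates on the dilated states}

\begin{lemma}\label{lem:states}
The function $\Xi$ is holomorphic near the closed sector $R>0$, $|\vartheta|\le\theta_0$, with values in the domain of $\Lambda$. It tends to zero as $R\to\infty$. The supremum $M$ is finite and is attained. Moreover,
\begin{equation}\label{eq:source}
R^{1/2}\|F(\rho)\|\le C|a|\,R^{-2}\min\{1,(R_0/R)^{1/2}\}\,\varpi(R)e^\Phi .
\end{equation}
\end{lemma}

\begin{proof}
1. By part (3) of Theorem \ref{thm:BC} and the Paley--Wiener theorem in the variable $s$, the function $\Psi(\rho)$ is holomorphic for $\Re\rho>0$, with values in the domain of $\Lambda$. It satisfies $\|\Psi(\rho)\|\le C_L/R$ for $|\vartheta|\le\theta_0$.

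For fixed $L$ and small $R$, the equation and the bound $\Lambda\geq\nu^2$ give $\Re\langle\Psi,\partial_s^2\Psi\rangle\geq(\nu-1)^2\|\Psi\|^2$ on each ray. Thus $\partial_s^2\|\Psi\|\geq(\nu-1)^2\|\Psi\|$ in the sense of distributions. Since $\|\Psi\|=\cO(e^{-s})$ as $s\to-\infty$, comparison gives $\|\Psi\|\le C_LR^{\nu-1}$ for small $R$. The function $\Psi_0$ is $\cO(R^{\mu+N})$ at zero and decays exponentially at infinity.

Now $\nu-1-\mu>0$, and $m\to\infty$ at $\theta_0$. So the quotient defining $M$ tends to zero as $R\to0$, as $R\to\infty$, and as $|\vartheta|\to\theta_0$. Hence $M$ is finite and attained.

\noindent
2. In the sector, $|e^{-Zr_1/N-\kappa r_2}|\le e^{-\kappa R\cos\vartheta-cR\sin\alpha}$. For $\alpha\le\pi/8$, the factor multiplying $\Psi_0$ in \eqref{eq:F0} is $\cO((1+R\sin\alpha)R^{-2})$. For $\alpha\geq\pi/8$, its product with $\cos^2\alpha\,\cY_{N-1,n-1}$ has norm $\cO(R^{-1}+R^{-2})$. To see this, integrate in $\hat x$ first: $Y_{N-1}$ is bounded, and $\int|x-y|^{-2}d\hat x$ has only a logarithmic singularity at $r_1=r_2$. It follows that
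\[
R^{1/2}\|F_0(\rho)\|\le CR^{\mu-2}e^{-\kappa R\cos\vartheta}.
\]
By \eqref{eq:chi}, $\kappa R(1-\cos\vartheta)\le C+\delta\chi|\vartheta|$ for large $L$. For $R\le R_0$, we also have $(R_0/R)^{1/2}\le Ce^{\tau K(s-s_0+|\vartheta|/10)}$. These bounds give \eqref{eq:source}.
\end{proof}

\subsection{Step 2. Location of the maximum}

\begin{lemma}\label{lem:max}
Assume \eqref{eq:contra}, with $\delta$ small enough. Along a subsequence there are a channel $(l,\ell)$ with $l<N$ and points $r_*\geq e^{-2}R_0$ such that
\begin{equation}\label{eq:large}
|w_{l\ell}(r_*)|\geq c\,M'\varpi(r_*),\qquad M'=Me^{\tau K(\log r_*-s_0)} .
\end{equation}
\end{lemma}

\begin{proof}
1. Put $g=\rho^{-\nu}\Xi$ and $\Phi_0=\log(R^{-\nu-1/2}\varpi(R))$. Then $\|g\|\le Me^{\Phi_0+\Phi}$, with equality at some point $\rho_*$. By the symmetry in Lemma \ref{lem:fiber}, we may assume that $\arg\rho_*\geq0$. Below, $R,s,\vartheta,\chi,\Omega,m$ and $K'$ are evaluated at $\rho_*$. With the derivative in $\vartheta$ taken from above, set
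\begin{equation}\label{eq:zeta}
\zeta=\partial_s\Phi-i\partial_\vartheta\Phi=(\partial_s\chi)\,m-i(\chi+\tau)m'-\tau|K'|(1-i/10),\qquad \sigma=\frac{\zeta(\zeta+2\nu)}{2\rho_*^2}.
\end{equation}
By convexity $m\le\theta_0m'$, so that $\Im\zeta+\frac1{10}\Re\zeta\le-\frac34(\chi+\tau)m'$. Hence
\begin{equation}\label{eq:zetalow}
|\zeta|\geq\tfrac12(\chi+\tau)m'\geq\tfrac\delta2(\chi+\tau).
\end{equation}
Since $\Re\zeta\geq-\tau$ and $\tau=o(\nu)$, the quantity $|\sigma|$ is comparable to $|\zeta|(|\zeta|+\nu)/R^2$. By \eqref{eq:chi},
\begin{equation}\label{eq:sigmalow}
|\sigma|\geq c\,(1+\tau\Omega).
\end{equation}

\noindent
2. Consider the disk of radius $J/|\zeta|$ about $\log\rho_*$ in the variable $\log\rho$, where $J\to\infty$ sufficiently slowly. The function $(1+m')^{-1}$ is Lipschitz and vanishes at $\theta_0$. By \eqref{eq:zetalow}, the disk therefore lies in the sector, and $1+m'$ varies on it by a bounded factor. Off the real axis, the second derivatives of $\Phi$ on the disk are $\cO((\chi+\tau)(1+m')^2)$, which is $\cO(|\zeta|^2/\tau)$. Moreover $|\partial_s\Phi_0|\le C(1+\chi/L)$, so $\Phi_0$ varies by $o(1)$.

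Suppose that the disk misses the real axis. Then on the disk
\begin{equation}\label{eq:affine}
\|(\rho/\rho_*)^{-\zeta}g(\rho)\|\le2\|g(\rho_*)\| .
\end{equation}
The same is true if the disk meets the axis and $\partial_\vartheta\Phi<0$ on its part above the axis. Indeed, $\Phi$ is even in $\vartheta$, so below the axis it is then smaller than the smooth function obtained by replacing $|\vartheta|$ with $\vartheta$.

When \eqref{eq:affine} holds, Cauchy's inequalities give $\|(D^j-\zeta^j)g\|=o(|\zeta|^j)\|g\|$ at $\rho_*$ for $j=1,2$. By \eqref{eq:source} and \eqref{eq:contra}, we have $\|\rho_*^{-\nu}F(\rho_*)\|=o(\Omega)\|g(\rho_*)\|$. Thus \eqref{eq:hyper} and \eqref{eq:sigmalow} imply
\begin{equation}\label{eq:quasi}
\|(A(\rho_*)-E-\sigma)g(\rho_*)\|=o(|\sigma|)\,\|g(\rho_*)\| .
\end{equation}

\noindent
3. Let $\zeta'$ be obtained from $\zeta$ by omitting the linear part $\delta\vartheta$ of $m$:
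\[
\zeta'=-\tau|K'|(1-i/10)+\delta\big[(\partial_s\chi)m_1-i(\chi+\tau)m_1'\big],\qquad |\zeta-\zeta'|\le3\delta(\chi+\tau).
\]
The first term has argument $\pi-\arctan(1/10)$. The second vanishes for $\vartheta\le\pi/3$. Otherwise its argument lies in $[3\pi/2,3\pi/2+0.088]$, because $m_1\le(\pi/72)m_1'$. In particular, $\tau|K'|\le2|\zeta'|$.

Suppose that $|\zeta'|\geq100\delta(\chi+\tau)$. Then
\[
\pi-0.13\le\arg\zeta\le3\pi/2+0.12,\qquad\mbox{and}\qquad \arg\zeta\le\pi-0.06\ \mbox{ if }\vartheta\le\pi/3 .
\]
If the disk meets the real axis, then $\partial_\vartheta\Phi=\delta(\chi+\tau)-\tau|K'|/10\le-8\delta(\chi+\tau)$ at $\rho_*$, and this derivative stays negative above the axis within the disk. So \eqref{eq:quasi} holds in either case.

The argument of $\zeta+2\nu$ lies between $-\pi/2$ and $o(1)$. It tends to zero unless $-\Im\zeta\geq c\nu$ along a subsequence, and in that event $\arg\zeta\geq3\pi/2-o(1)$. Since $\arg\sigma=\arg\zeta+\arg(\zeta+2\nu)-2\vartheta$ and $2\vartheta<3\pi/4$, we obtain
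\[
\pi/6\le\arg\sigma\le\pi-1/20 .
\]
Consequently, $\lambda=E+\sigma$ belongs to $\Sigma$, and $\Im\lambda\geq c|\sigma|$. If $|\sigma|\to\infty$, then \eqref{eq:sigmalow} and \eqref{eq:quasi} contradict part (1) of Lemma \ref{lem:fiber}. If $\sigma$ is bounded, then $\Omega\to0$ and $\lambda$ has a non-real limit, which contradicts part (2).

\noindent
4. We may thus assume that $|\zeta'|\le100\delta(\chi+\tau)$, so $\tau|K'|\le200\delta(\chi+\tau)$. If $s\le s_0-2$, then $|K'|=1$ and $\chi\le\tau$, which is impossible for $\delta<1/400$. Therefore $s\geq s_0-2$. It follows that
\[
\tau\le C\chi,\qquad \Omega\le1/\chi\to0,\qquad |\zeta|\le C\delta\chi,\qquad |\sigma|\le C\delta ,
\]
with constants independent of $\delta$. If $\chi\vartheta\to\infty$, the disk misses the real axis for a suitable $J$, and \eqref{eq:quasi} holds. By \eqref{eq:sigmalow}, the limit of $E+\sigma$ differs from $e_N$, and it is within $C\delta$ of $e_N$. For small $\delta$, this again contradicts part (2) of Lemma \ref{lem:fiber}. So we may assume that $\chi\vartheta$ converges.

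\noindent
5. Put $t=\chi(\log\rho-s)$, $t_*=i\chi\vartheta$, and $G(t)=g(\rho)/\|g(\rho_*)\|$. On bounded sets of $t$, the function $\Phi$ is Lipschitz in $t$ with constant $C\delta$, and $\Phi_0$ varies by $o(1)$. Thus
\[
\|G(t)\|\le e^{C\delta|t-t_*|+o(1)} .
\]
Cauchy's inequalities on a circle of radius $1/\delta$ give $\|G'(t_*)\|\le C\delta$ and $\|G''(t_*)\|\le C\delta^2$. By \eqref{eq:hyper} and \eqref{eq:chi},
\[
\|(A(\rho_*)-e_N)G(t_*)\|\le C\delta+o(1).
\]
Take $\delta$ so small that $C\delta<c_1/2$. Part (3) of Lemma \ref{lem:fiber} provides a channel for which the holomorphic function
\[
p(t)=\langle\varphi_{Nl},G(t)^R_{l\ell}\rangle
\]
is bounded away from zero at $t_*$. By Montel's theorem, $p$ converges to an entire function that is not identically zero. Choose a real $t'\in[0,1]$ at which the limit does not vanish, and put $r_*=Re^{t'/\chi}$.

It remains to compare $p(t')$ with $w_{l\ell}(r_*)$. For $r\geq e^{-3}R_0$ and $r_1\le2b(r)$, the point $(r_1,r)$ has
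\begin{equation}\label{eq:close}
0\le\log(\rho/r)\le Cb(r)^2/r^2=o\big((L+r)^{-1}\big).
\end{equation}
So on the range of integration in \eqref{eq:w} with $r=r_*$, we have $(\rho/r_*)^\nu\to1$ and $t\to t'$ uniformly. Substitute $r_1=r_*\tan(\xi/R)$. The function $\tilde\varphi_l\,dr_1/d\xi$ converges in $L^2$ to $\varphi_{Nl}(\xi)$. Cauchy's formula in $t$, applied for each $\xi$, allows us to replace $t$ by $t'$ with an error $o(1)$ in $L^2$. Hence
\[
w_{l\ell}(r_*)=r_*^\nu R^{1/2}\|g(\rho_*)\|\,(p(t')+o(1)).
\]
Finally, $\|g(\rho_*)\|=Me^{\Phi_0+\Phi}$, and the exponent differs by $\cO(1)$ from its value at $r_*$. This proves \eqref{eq:large}.
\end{proof}

\subsection{Step 3. Reduction to radial equations}

Let $r_+=\min\{r_*,R_0\}$ and $r_-=(1-L^{-1/2})r_+$. For $r\geq r_-$, consider the disk $|\log\rho-\log r|\le(L+r)^{-1}$. On it, $\varpi(|\rho|)\le C\varpi(r)$ and $Me^\Phi\le CM'$. By \eqref{eq:close}, the values $\Xi(r_1,r)$ with $r_1\le2b(r)$ are given, for each $\alpha$, by Cauchy's formula on the boundary of this disk. Let $\|\cdot\|_r$ denote the norm of $L^2((0,2b(r));\cK)$ in the variable $r_1$ at fixed $r_2=r$. Minkowski's inequality and \eqref{eq:source} give
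\begin{equation}\label{eq:trace}
\|\Xi\|_r+\frac{\|D\Xi\|_r}{L+r}\le CM'\varpi(r),\qquad \|F\|_r\le o(1)\Big(\frac{R_0}r\Big)^{1/2}\frac L{r^2}\,M'\varpi(r).
\end{equation}
Thus $w=w_{l\ell}$ satisfies $|w|\le CM'\varpi$. The same argument, with the decay of $\Xi$, shows that $w/\varpi\to0$ as $r\to\infty$.

Put $q_\ell=\ell(\ell+1)r^{-2}-2z/r+\kappa^2$. Testing $(H-E)\Xi=F$ against $\tilde\varphi_l$, we find
\[
\tfrac12(-w''+q_\ell w)=\int_0^\infty\Big\{\tilde\varphi_l(F-W\Xi)_{l\ell}-\big[(\mathfrak h_l-e_N+\tfrac12\partial_r^2)\tilde\varphi_l\big]\Xi_{l\ell}-\partial_r\tilde\varphi_l\,\partial_r\Xi_{l\ell}\Big\}\,dr_1 .
\]
On the support of $\tilde\varphi_l$ we have $|W|\le Cr_1/r^2$, so the term containing $W$ is $\cO(r^{-2}M'\varpi)$. The last two terms are supported in $r_1\geq b$, where $\varphi_{Nl}$ is exponentially small. In the last one, we write $r\partial_r=D-r_1\partial_{r_1}$ and integrate by parts in $r_1$. Since $\partial_r\tilde\varphi_l=\cO(e^{-cb}/r)$ and $(L+r)/r^2\le C$, both terms are $\cO(e^{-cb}M'\varpi)$. Recalling that $b^4=r^2/L$, we obtain
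\begin{equation}\label{eq:ode}
|-w''+q_\ell w|\le\epsilon(r)\frac L{r^2}M'\varpi,\qquad \epsilon(r)=\frac CL+Cb^4e^{-cb}+o(1)\Big(\frac{R_0}r\Big)^{1/2}.
\end{equation}

\subsection{Completion of the proof of Theorem \ref{thm:weighted}}

Since $b\geq c\tau^{1/4}$ on $[r_-,\infty)$, we have $\sup\epsilon(r)\to0$. Since $\tau\le\log L$, we also have $\epsilon(r)\le L^{-2/3}$ for $r\geq\mu/(2\kappa)$. The index $\ell$ lies between $n-1$ and $n+2N-3$. The value $\ell=n-1$ forces $l=N-1$, and then \eqref{eq:norm} holds. Lemma \ref{lem:ode} of the appendix therefore applies to $w/(CM')$. It gives $|w(r_*)|=o(M'\varpi(r_*))$, which contradicts \eqref{eq:large}. This proves Theorem \ref{thm:weighted}. \qed

\section{The Stark coupling to the open channel}\label{sec:stark}

Suppose that $E_L^\pm$ is real for infinitely many $L$. By Theorem \ref{thm:BC} and Proposition \ref{prop:exist}, we have a sequence of nonzero eigenfunctions to which Theorem \ref{thm:weighted} applies. Put
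\[
\beta=\frac Z{N-1},\qquad \omega=e_N-e_{N-1}\in(0,\beta^2/2).
\]
We fix $\delta$ as in Theorem \ref{thm:weighted} and so small that
\begin{equation}\label{eq:delta}
\pi\delta/3<\min\{\omega/4,\ \beta^2/8\},
\end{equation}
and we fix the corresponding $\tau$. Note that $a\neq0$, since $a=0$ would give $M=0$ and hence $\Psi=0$.

\subsection{The limit equation}

We now use the variables $t=\rho/\sqrt L$ and $\xi=\sqrt L\,\alpha$. Define
\[
G_L(t,\xi)=La^{-1}\rho^{-\mu}\,\Xi(\rho,\alpha),
\]
extended by zero to all $\xi>0$. For $|t|>2\sqrt\tau$ and $|\arg t|<\theta_0$, Theorem \ref{thm:weighted} gives
\begin{equation}\label{eq:growth}
\|G_L(t)\|_{L^2((0,\infty);\cK)}\le C\exp\big[(|t|^2+\tau)\,m(|\arg t|)\big].
\end{equation}
Consider the channel $(l,\ell)=(N-2,n)$, which contains the circular state of the ion at the level $N-1$. Along a subsequence, this component of $G_L$ converges weakly, and locally uniformly in $t$, to a holomorphic $L^2(0,\infty)$-valued function $G(t)$ satisfying \eqref{eq:growth}. Put
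\[
\varphi_+(r)=r^Ne^{-Zr/N},\qquad \varphi_-(r)=r^{N-1}e^{-\beta r}.
\]

\begin{lemma}\label{lem:limit}
With $l=N-2$, let
\[
\mathcal M=\frac1{2t}\Big(-\partial_\xi^2+\frac{l(l+1)}{\xi^2}+\xi^2+1\Big)-\frac Z\xi-te_N .
\]
There is a constant $\gamma>0$ such that
\begin{equation}\label{eq:limit}
\partial_tG=\mathcal MG+\gamma\,\xi\,\varphi_+(t\xi)\,e^{-\xi^2/2},
\end{equation}
weakly, when tested against functions in $\xi^{l+1}C_c^\infty([0,\infty))$.
\end{lemma}

\begin{proof}
Acting on $G_L$, the kinetic energy in this channel is
\[
\frac1{2Lt^2}\Big(-(t\partial_t+\mu)^2-L\partial_\xi^2+\frac{l(l+1)}{\sin^2\alpha}+\frac{n(n+1)}{\cos^2\alpha}\Big).
\]
For bounded $\xi$, we have $\mu/L\to1$ and $(n(n+1)\cos^{-2}\alpha-\mu^2)/L\to\xi^2+1$. The term $Z/r_1$ tends to $Z/(t\xi)$. The other two Coulomb terms are $\cO(L^{-1/2})$ as operators on $\cK$, so they drop out by \eqref{eq:growth}. The test functions lie in the domain of the operator, and the coefficients, once applied to them, converge in $L^2$. Thus $La^{-1}\rho^{-\mu}(H-E)\Xi$ converges in this channel to $t^{-1}(\mathcal M-\partial_t)G$.

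We turn to the source $-L\rho^{-\mu}(F_0\pm\cS F_0)$. For bounded $\xi$, the exchange term is $\cO(e^{-c\sqrt L})$. The second term of \eqref{eq:F0} has no component in this channel. Furthermore,
\[
LW\to\frac\xi t\,\hat x\cdot\hat y,\qquad \rho^{-\mu}r_2^\mu e^{-\kappa r_2}\to e^{-\xi^2/2},\qquad r_1\to t\xi .
\]
By \eqref{eq:Y}, only the part $\frac12(\hat x_1-i\hat x_2)(\hat y_1+i\hat y_2)$ of $\hat x\cdot\hat y$ connects the two channels, and
\[
\langle\cY_{N-2,n},\ \hat x\cdot\hat y\ \cY_{N-1,n-1}\rangle=\frac{c_{N-2}}{2c_{N-1}}\,\frac{c_{n-1}}{c_n}\ \longrightarrow\ \gamma\equiv\frac{c_{N-2}}{2c_{N-1}}>0 .
\]
This proves \eqref{eq:limit}.
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{thm:main}}

We show that \eqref{eq:growth} and \eqref{eq:limit} are incompatible. Since $\mathfrak h_{N-2}\varphi_-=e_{N-1}\varphi_-$, differentiation shows that
\[
\Theta(t,\xi)=e^{\omega t^2/2+\xi^2/2}\varphi_-(t\xi)\qquad\mbox{satisfies}\qquad\partial_t\Theta=-\mathcal M\Theta .
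\]
For large $S$, let $\Gamma_S$ be the arc $t=Se^{i\vartheta}$, $|\vartheta|\le\pi/3$. On it, $\|G(t)\|\le Ce^{\pi\delta S^2/3}$. Put $\eta_S(\xi)=\eta(\xi-\beta S/2)$ and
\[
I(t)=\int_0^\infty\eta_S\,\Theta\,G\,d\xi .
\]
By Lemma \ref{lem:limit},
\begin{equation}\label{eq:Iprime}
I'(t)=\gamma e^{\omega t^2/2}\int_0^\infty\eta_S\,\xi\,\varphi_-(t\xi)\varphi_+(t\xi)\,d\xi+\int_0^\infty\big([\mathcal M,\eta_S]\Theta\big)G\,d\xi .
\end{equation}
Without the cutoff, the first integral equals $d\,t^{-2}$, where $d=\int_0^\infty r\varphi_-\varphi_+\,dr>0$. The commutator is supported where $\xi=\beta S/2+\cO(1)$. On $\Gamma_S$, both the last term of \eqref{eq:Iprime} and the error made by removing the cutoff from the first term are therefore bounded by
\[
\exp\Big[S^2\Big(\frac\omega2\cos2\vartheta-\frac{\beta^2}2\cos\vartheta+\frac{\beta^2}8+\frac{\pi\delta}3\Big)+\cO(S)\Big].
\]
The sum of the first three terms in parentheses is a convex function of $\cos\vartheta\in[1/2,1]$. It is at most $-\beta^2/8$ at both ends, because $0<\omega<\beta^2/2$. By \eqref{eq:delta}, these errors are $\cO(e^{-cS^2})$.

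At the endpoints of $\Gamma_S$, we have $|e^{\omega t^2/2}|=e^{-\omega S^2/4}$, and $\xi^2/2-\beta\xi\,\Re t\le0$ on the support of $\eta_S$. Hence $I=\cO(e^{-cS^2})$ at the endpoints, again by \eqref{eq:delta}. Integrating \eqref{eq:Iprime} along the arc, we conclude that
\[
\lim_{S\to\infty}\ \gamma d\int_{\Gamma_S}t^{-2}e^{\omega t^2/2}\,dt=0 .
\]
On the other hand, we can integrate by parts and then move the contour to the imaginary axis. The endpoints lie in the sectors where $e^{\omega t^2/2}$ decays, so
\[
\lim_{S\to\infty}\int_{\Gamma_S}t^{-2}e^{\omega t^2/2}\,dt=\omega\int_{-i\infty}^{i\infty}e^{\omega t^2/2}\,dt=i\sqrt{2\pi\omega}\neq0 .
\]
This contradiction shows that $E_L^\pm$ is real for at most finitely many $L$. Since $\Im E_L^\pm\le0$ by Theorem \ref{thm:BC}, Proposition \ref{prop:exist} completes the proof of Theorem \ref{thm:main}. \qed

\section{Appendix: An estimate for the radial equations}\label{sec:app}

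We keep the notation of section \ref{sec:weighted}. Let $r_c=\mu/\kappa$, which is comparable to $L^2$ and is essentially the radius of the circular orbit.

\begin{lemma}\label{lem:ode}
Let $e^{-2}R_0\le r_+\le R_0$, $r_-=(1-L^{-1/2})r_+$, and $n-1\le\ell\le n+2N-3$. Suppose that $w\in H^2_{\rm loc}([r_-,\infty))$ satisfies $|w|\le\varpi$, that $w/\varpi\to0$ at infinity, and that
\[
|-w''+q_\ell w|\le\epsilon(r)Lr^{-2}\varpi ,
\]
where $\epsilon(r)\le\epsilon$ everywhere and $\epsilon(r)\le L^{-2/3}$ for $r\geq r_c/2$. If $\ell=n-1$, suppose also that $w(R_0)=0$. Then, for large $L$,
\[
|w|\le C(\epsilon+L^{-1/6})\,\varpi\qquad\mbox{on }[r_+,\infty).
\]
\end{lemma}

\begin{proof}
1. We may assume that $w$ is real and that $\epsilon\geq1/L$, and we drop the constant factor $R_0^{-1/2}$ from $\varpi$. The function $u=r^\mu e^{-\kappa r}$ solves $u''=qu$, with $q=\mu(\mu-1)r^{-2}-2z/r+\kappa^2$. If $j=\ell-n+1$, then $q_\ell=q+(2jn+\cO(1))r^{-2}$. The term $\cO(1)$ only adds $C/L$ to $\epsilon(r)$, so we may work with
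\[
\mathcal Q=-\partial_r^2+q+2jn\,r^{-2}.
\]
We have $\varpi=v+e^{-5\mu}v_1$, where $v=r^{1/2}u$ and $v_1=r^{\mu+1/2}$. These satisfy
\[
\mathcal Qv=\Big(\frac{2jn-\mu+\frac14}{r^2}+\frac\kappa r\Big)v,\qquad \mathcal Qv_1=\Big(\frac{2jn-\mu+\frac14}{r^2}-\frac{2z}r+\kappa^2\Big)v_1 .
\]
For $r\le4r_c$, we have $e^{-5\mu}v_1\le e^{-\mu}v$. For $r\geq4r_c$, we have $\kappa/r\geq4\mu/r^2$ and $\kappa^2-2z/r\geq\kappa^2/2$. Hence
\begin{equation}\label{eq:super}
\mathcal Q\varpi\geq\tfrac12Lr^{-2}\varpi
\end{equation}
for all $r$ if $j\geq1$, and for $r\geq4r_c$ if $j=0$. The comparison principle for $\mathcal Q$ holds on these ranges, because $\varpi$ is a positive strict supersolution.

\noindent
2. Let $j\geq1$. The potential $q$ is nonnegative outside $[r_c/3,4r_c]$. On that interval, $q\geq-CL^2r^{-2}$ and $\varpi(r_-)\le e^{-L}\varpi(r)$. By \eqref{eq:super}, the function $C\epsilon\varpi+\varpi(r_-)$ is therefore a barrier for $\pm w$. Since $\varpi(r_-)\le e^{-c\sqrt L}\varpi(r)$ for $r\geq r_+$, the lemma follows in this case.

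\noindent
3. Let $j=0$, $f=\mathcal Qw$, and $p=w/u$. Then $(u^2p')'=-uf$, and $|p|\le2r^{1/2}$ for $r\le4r_c$. We claim that
\begin{equation}\label{eq:pprime}
|p'|\le C(\epsilon+L^{-1/6})\,r^{-1/2}\qquad\mbox{on }[r_+,4r_c].
\end{equation}
By the mean value theorem, $|p'(r')|\le CL^{1/2}r_+^{-1/2}$ at some $r'\in[r_-,(r_-+r_+)/2]$. For $r\le r_c$, we integrate from $r'$. The initial value is negligible, since $u(r')\le e^{-c\sqrt L}u(r)$ on $[r_+,r_c]$. For $r\le r_c/2$, we have $(r^{-1/2}u^2)'\geq\frac12Lr^{-3/2}u^2$. Thus $\int_{r'}^ru|f|\le C\epsilon r^{-1/2}u(r)^2$, which gives \eqref{eq:pprime} in this range.

On $[r_c/2,4r_c]$, the function $u$ has its maximum at $r_c$, and $(\log u)''\le-cL/r_c^2$. Let $I_r$ be $[r_c/2,r]$ if $r\le r_c$, and $[r,4r_c]$ if $r\geq r_c$. Then $\int_{I_r}u^2\le CL^{-1/2}r_c\,u(r)^2$, and so
\[
\int_{I_r}u|f|\le CL^{-2/3}\cdot Lr_c^{-3/2}\cdot L^{-1/2}r_c\,u(r)^2=CL^{-1/6}r_c^{-1/2}u(r)^2 .
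\]
This proves \eqref{eq:pprime} up to $r_c$. For $r\geq r_c$, we integrate from infinity, where $u^2p'=uw'-u'w$ tends to zero because $w$ and $w''$ grow at most polynomially. Beyond $4r_c$, the product $u\varpi$ decays at least at the rate $\kappa/4$. Hence $\int_{4r_c}^\infty u|f|\le CL^{-2/3}r_c^{-1/2}u(4r_c)^2$, and \eqref{eq:pprime} follows.

Since $p(R_0)=0$ and $R_0\le e^2r_+$, integration of \eqref{eq:pprime} gives the required bound on $[r_+,4r_c]$. The comparison principle and \eqref{eq:super} extend it to $r\geq4r_c$.
\end{proof}

\end{document}
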